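\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\w}{\omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Aff}{\mathit{Aff}}
\newcommand{\Cob}{\mathcal{C}ob}
\newcommand{\algcob}{\mathit{algCob}}
\newcommand{\Gr}{\mathrm{Griff}}
\newcommand{\cl}{\mathit{cl}}
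\newcommand{\ch}{\mathit{ch}}

\title[Lagrangian cobordisms and tropical Chow groups]{Lagrangian cobordisms, tropical Chow groups and a tropical Bloch formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a closed oriented tropical affine manifold and $X(B)$ its Lagrangian torus fibration. We prove that, after inverting small primes, the cobordism group of immersed Lagrangians in $X(B)$ with vanishing Maslov classes is isomorphic to the tropical Chow group of $B$, and that algebraic Lagrangian cobordism corresponds exactly to algebraic equivalence. The main step is a Bloch formula which computes the integral Chow groups of every closed smooth tropical variety. It implies that homologically trivial cycles on such a variety are smash-nilpotent, and the tropical Voevodsky conjecture for tropical abelian varieties. We also show that the Griffiths group of a very general tropical Jacobian of genus $3$ is $\Q^{15}\oplus(\Q/\Z)^6$, with flux as a complete invariant, while for some special Jacobians it is uncountable.
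\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts that Lagrangians up to cobordism behave like algebraic cycles up to rational equivalence. The prediction is most concrete for the torus fibration
$$X(B):=T^*B/T^*_\Z B\longrightarrow B$$
over a tropical affine manifold, where one can use tropical cycles in $B$. Sheridan--Smith \cite{SS} observed that a Lagrangian lift of a tropical rational equivalence, when it exists, is a cylindrical cobordism. Corradini \cite{Cor25} introduced \emph{algebraic Lagrangian cobordism} as a candidate mirror to algebraic equivalence, and tested it on the Ceresa cycle. By matching Zharkov's tropical flux \cite{Zha} with a symplectic flux, she proved that the Lagrangian Ceresa cycle of a generic curve $C$ of type $K4$ has infinite order in the group $\algcob^{or}(X(J(C)))$.

These results leave open whether the groups on the two sides agree, and what they are. For cobordism groups of suitable branes, there are complete computations for the $2$-torus \cite{Hau} and for tropical Lagrangians in bielliptic surfaces \cite{MBa}. On the tropical side, the image of the cycle class map is studied in \cite{JRS,AP20}, and nonzero elements of its kernel are detected in \cite{Zha,ACM,MBb}. We know of no earlier criterion for a tropical cycle of arbitrary codimension to be rationally or algebraically trivial.

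We prove that the two sides agree in every dimension, and we compute them. As in \cite{Cor25}, Lagrangians are closed, oriented and immersed. A Lagrangian in $X(B)$ has Maslov classes in degrees $1,5,9,\dots$. We write $\Cob^{gr}\subset\Cob^{or}$ and $\algcob^{gr}\subset\algcob^{or}$ for the subgroups generated by Lagrangians on which these vanish. When $\dim B\leq4$, these are the Lagrangians which admit a grading.

\begin{theorem}\label{intro_mirror}
Let $B$ be a closed oriented tropical affine manifold of dimension $n$, and let $R=\Z[1/(2\cdot n!)]$. There is a Chern character which gives isomorphisms
\begin{align*}
\Cob^{gr}(X(B))\otimes R&\cong CH_*(B)\otimes R,\\
\algcob^{gr}(X(B))\otimes R&\cong \big(CH_*(B)/\text{algebraic equivalence}\big)\otimes R,\\
\algcob^{gr}(X(B))_{hom}\otimes R&\cong \Gr_*(B)\otimes R.
\end{align*}
It sends a Lagrangian lift of a tropical cycle $Z$ to $Z$ plus cycles of lower dimension.
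\end{theorem}

The full groups $\Cob^{or}(X(B))\otimes R$ and $\algcob^{or}(X(B))\otimes R$ are computed in Theorem \ref{full_mirror}.

The main step is tropical, and holds with integer coefficients. Let $\Aff$ be the sheaf of affine functions with integer slopes and real constant terms. On a tropical affine manifold, let $\A^p=\Lambda^p_\Z\Aff$. The definition on a general smooth tropical variety is in Section \ref{background}.

\begin{theorem}\label{intro_bloch}
Let $Y$ be a compact smooth tropical variety of dimension $n$ with no points at infinity. For $0\leq p\leq n$ there is a natural isomorphism
$$CH_{n-p}(Y)\cong H^p(Y,\A^p).$$
\end{theorem}

This is an analogue of the formula $CH^p=H^p(\mathcal K_p)$ of Bloch and Quillen \cite{Qui}. Unlike its classical model it is computable: on a torus, the right-hand side is a matter of linear algebra. Theorem \ref{alg_theorem} identifies the algebraically trivial classes in the same terms.

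Our first application concerns the setting of \cite{Zha,Cor25}.

\begin{theorem}\label{intro_threefold}
Let $B=\R^3/Q\Z^3$ with $Q$ symmetric and positive definite.
\begin{enumerate}
\item Suppose that the six entries of $Q$ are algebraically independent over $\Q$. Then the tropical flux is injective on $\Gr_1(B)$, and
$$\Gr_1(B)\cong\Q^{15}\oplus(\Q/\Z)^6,\qquad \algcob^{or}(X(B))_{hom}\otimes\Z[\tfrac16]\cong(\Gr_1(B)\oplus\Z^9)\otimes\Z[\tfrac16].$$
\item Suppose that $B$ is the Jacobian of a curve of type $K4$ in which two adjacent edges have the same length, the five resulting lengths being algebraically independent. Then the kernel of the flux on $\Gr_1(B)$ contains a copy of $\R$, and $\algcob^{or}(X(B))$ is uncountable.
\end{enumerate}
\end{theorem}

Part (1) shows that $\algcob^{or}(X(B))$ is not finitely generated. This is the analogue of Bardelli's theorem \cite{Bar} expected in \cite{Cor25}. It also shows that the group has finite rank, so the analogue of Nori's stronger theorem \cite{Nor} is false. Part (2) has no classical counterpart, since classical Griffiths groups are countable.

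Our second application concerns self-products. Corradini \cite{Cor26} proved that if $Z$ is algebraically trivial, then $r!\cdot Z^{\times r}$ is rationally trivial for large $r$. Following Voevodsky, she conjectured this for numerically trivial cycles. She also raised the homologically trivial case, the case of the Ceresa cycle, and the removal of the factorial.

\begin{theorem}\label{intro_nilpotence}
Let $Y$ be as in Theorem \ref{intro_bloch}. If $Z$ is a homologically trivial cycle on $Y$, then $Z^{\times r}$ is rationally trivial on $Y^r$ for large $r$. If $Y$ is a polarised tropical torus, this conclusion holds if and only if $Z$ is numerically trivial.
\end{theorem}

Here is an outline of the proofs. We allow the cells of a tropical cycle to carry weights in $\Lambda^b\Aff$, and extend the corner locus to a differential which lowers both $b$ and the dimension. This gives a resolution of $\A^p$ ending in the sheaf of cycles. The key point is that all its other terms are soft. One would like to prove this with barycentric coordinates, but when lengths are incommensurable there may be no triangulation with rational slopes. We therefore treat the real constants as additional coordinates, and triangulate the resulting larger space. Symplectically, the local Legendrian lifts of a Lagrangian $L$ form a torsor under $\Aff$. If $\lambda_L$ is its class and $f:L\to B$ is the projection, the Chern character is $f_*\exp(\lambda_L)$. The $h$-principle, in the form given by Rathel-Fournier \cite{RF} after Eliashberg, shows that it is an isomorphism onto the same cohomology groups.

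Our weighted chains are modelled on Esterov's polynomial weights \cite{Est} and on the $\delta$-forms of Gubler--K\"unnemann and Mihatsch \cite{Mih}. The local exactness of our resolution is an integral version of the tropical Deligne resolution of Amini--Piquerez \cite{AP24}. A different tropical Gersten resolution, on the Zariski site of an algebraic variety, is due to Mikami \cite{Mik}.

\subsection*{Structure of the paper}
Section \ref{tropical} proves Theorem \ref{intro_bloch} and the first part of Theorem \ref{intro_nilpotence}. Section \ref{algebraic} treats algebraic equivalence. Section \ref{symplectic} proves Theorem \ref{intro_mirror}. Section \ref{tori} computes the Chow groups of tropical tori, and completes the proofs of Theorems \ref{intro_threefold} and \ref{intro_nilpotence}. Section \ref{remarks} returns to the Ceresa cycle and discusses the scope of the results.

\subsection*{Notation}
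Tensor and exterior products are over $\Z$, and $\R$ is regarded as a discrete group. Thus $\Lambda^s\R$ is a nonzero $\Q$-vector space for every $s\geq1$. The symbol $\pm$ in a formula denotes a sign depending only on degrees and dimensions.

\section{Tropical Chow groups and the Bloch formula}\label{tropical}

After fixing definitions, we construct a complex of sheaves ending in the sheaf of tropical cycles. We then prove that its other terms are soft and that it resolves $\A^p$.

\subsection{Tropical background}\label{background}

An \emph{affine function} has integer slope and real constant term. A \emph{polyhedron} $\sigma\subset\R^m$ is defined by finitely many affine inequalities. We write $T_\sigma\subset\Z^m$ for its tangent lattice, $\Aff(\sigma)$ for the group of affine functions on it, and $I_\sigma$ for the kernel of $\Aff(\R^m)\to\Aff(\sigma)$. A \emph{PL function} is continuous and piecewise affine.

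A \emph{smooth tropical variety} $Y$ of dimension $n$ is a paracompact Hausdorff space with an integral affine atlas modelled on open subsets of $n$-dimensional Bergman fans of matroids. We do not allow points at infinity, and call $Y$ \emph{closed} if it is compact. We consider Bergman fans through their supports and up to isomorphism. They are stable under products, tangent cones, and quotients by rational subspaces of the lineality space. A \emph{tropical affine manifold} is modelled on $\R^n$. A \emph{curve} is a closed connected smooth tropical variety of dimension one, that is, a connected finite metric graph without leaves.

A \emph{$k$-cycle} is a locally finite balanced $k$-dimensional polyhedral complex with integer weights of either sign, taken up to refinement. For $Y$ closed we use the usual equivalence relations \cite{AR,AHR,Zha,Cor26}.
\begin{itemize}
\item The cycles $Z_-$ and $Z_+$ are \emph{rationally equivalent} if some cycle on $Y\times\R$ agrees with $Z_-\times\R$ near $-\infty$ and with $Z_+\times\R$ near $+\infty$. The quotient is $CH_k(Y)$.
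\item Let $C$ be a curve and $c\in C$. Let $\phi_c$ be the function near $c$ which has slope one on one outgoing edge and vanishes on the others. The \emph{fibre} of a cycle $\Gamma$ on $C\times Y$ is $\Gamma_c=\mathrm{div}(\phi_c)\cdot\Gamma$. The differences $\Gamma_c-\Gamma_{c'}$ generate the \emph{algebraically trivial} cycles. Gluing a rational equivalence to its reflection gives an algebraic equivalence over a circle.
\item A cycle is \emph{homologically trivial} if its tautological class in integral tropical homology vanishes. The group $\Gr_k(Y)$ consists of these cycles modulo algebraically trivial ones.
\end{itemize}

Let $\A^p$ be the quotient of $\Lambda^p\Aff_Y$ by the sections which restrict to zero in $\Lambda^p\Aff(\sigma)$ on every polyhedron $\sigma$. The same construction applied to $\Aff_Y/\R$ gives the sheaf $\Omega^p$ of tropical $p$-forms. Both pull back along tropical maps. Splitting off the functions which vanish at $y$ gives
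\begin{equation}\label{stalk}
\A^p_y=\bigoplus_s\Omega_y^{p-s}\otimes\Lambda^s\R.
\end{equation}
In particular, the kernel of $\A^p\to\Omega^p$ is $\R\wedge\A^{p-1}$. We put
$$\HH^{p,q}(Y):=H^q(Y,\A^p).$$

Tropical homology has coefficients in the duals $F_k$ of the stalks of $\Omega^k$. We use integral Poincar\'e duality \cite{JRS,GS} in the following form.

\begin{theorem}\label{PD}
Let $Y$ be smooth of dimension $n=p+k$. Contraction with the fundamental chain is a quasi-isomorphism from $\Omega^p$ to the complex of sheaves of Borel--Moore $(n-\bullet)$-chains with coefficients in $F_k$. Thus $H^i(U,\Omega^p)\cong H^{BM}_{n-i}(U,F_k)$ for every open $U\subset Y$.
\end{theorem}

\subsection{Balanced chains}

A \emph{$d$-chain of weight $b$} is given locally by a finite polyhedral complex with an element $\alpha_\sigma\in\Lambda^b\Aff(\sigma)$ for each $d$-cell $\sigma$, up to refinement. Let $\tau$ be a $(d-1)$-cell. In a chart, choose a complement $T'$ to $T_\tau$ in $\Z^m$. For each $d$-cell $\sigma\supset\tau$, let $n_\sigma$ be the generator of $T_\sigma\cap T'$ pointing into $\sigma$. For an integral vector $v$, let $\iota_v$ be the antiderivation of $\Lambda^\bullet\Aff$ with $\iota_vh=dh(v)$.

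\begin{definition}
The chain $\alpha$ is \emph{balanced} if
$$\sum_{\sigma\supset\tau}\alpha_\sigma|_\tau\otimes n_\sigma=0\quad\text{in }\Lambda^b\Aff(\tau)\otimes T'$$
for every $\tau$. In this case we set
$$(\partial\alpha)_\tau:=\sum_{\sigma\supset\tau}(\iota_{n_\sigma}\alpha_\sigma)|_\tau\in\Lambda^{b-1}\Aff(\tau).$$
We write $\K_d^b$ for the sheaf of balanced $d$-chains of weight $b$.
\end{definition}

Changing $T'$ replaces $n_\sigma$ by $n_\sigma+h(n_\sigma)$ for a linear map $h:T'\to T_\tau$. By balancing, this does not change $\partial\alpha$. The contributions on the two sides of a new wall cancel, so $\partial$ is compatible with refinement. The sheaf $\K_d^0$ is the sheaf of $d$-cycles.

We compare $\partial$ with the ordinary boundary in a chart. A co-orientation of $\sigma$ is a generator $\ell_\sigma$ of the top exterior power of $I_\sigma$. If $u_\sigma\in I_\tau$ has slope one along $n_\sigma$, the induced co-orientation of $\tau$ is $\ell_\sigma\wedge u_\sigma$. Put
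\begin{equation}\label{chain}
c(\alpha):=\sum_\sigma[\sigma]\otimes(\ell_\sigma\wedge\alpha_\sigma),
\end{equation}
where $[\sigma]$ is co-oriented by $\ell_\sigma$ and $\alpha_\sigma$ is extended to $\R^m$ in any way. This is an ordinary polyhedral chain with coefficients in $\Lambda^{m-d+b}\Aff(\R^m)$, independent of the choices.

\begin{lemma}\label{boundary}
The chain $c(\alpha)$ is closed if and only if $\alpha$ is balanced and $\partial\alpha=0$. If $\alpha$ is balanced, then $\partial c(\alpha)=c(\partial\alpha)$. Consequently $\partial\alpha$ is balanced and $\partial^2\alpha=0$.
\end{lemma}
\begin{proof}
Identify $\Aff(\tau)$ with the functions constant along $T'$, so that $\Aff(\R^m)=I_\tau\oplus\Aff(\tau)$. On $\sigma$ we have
$$\alpha_\sigma=\alpha_\sigma|_\tau+u_\sigma\wedge(\iota_{n_\sigma}\alpha_\sigma)|_\tau.$$
Co-orient the cells $\sigma\supset\tau$ so that they all induce $\ell_\tau$. Then $\ell_\sigma=\pm\iota_{n_\sigma}\ell_\tau$, and the coefficient of $[\tau]$ in $\partial c(\alpha)$ is
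$$\pm\sum_\sigma\iota_{n_\sigma}\ell_\tau\wedge\alpha_\sigma|_\tau\ +\ \ell_\tau\wedge\sum_\sigma(\iota_{n_\sigma}\alpha_\sigma)|_\tau.$$
The two terms have different degrees in $I_\tau$. The map $v\mapsto\iota_v\ell_\tau$ is an isomorphism $T'\to\Lambda^{m-d}I_\tau$, so the first term vanishes exactly when $\alpha$ is balanced at $\tau$. This proves the first two assertions. For the last, apply the first to $\partial\alpha$.
\end{proof}

If $\phi$ is PL and $\alpha$ is balanced, then $\phi\wedge\alpha$ is balanced, and
\begin{equation}\label{leibniz}
\big(\partial(\phi\wedge\alpha)+\phi\wedge\partial\alpha\big)_\tau=\sum_{\sigma\supset\tau}d\phi|_\sigma(n_\sigma)\,\alpha_\sigma|_\tau.
\end{equation}
This vanishes where $\phi$ is affine. For a cycle $Z$ it says that $\partial(\phi\wedge Z)$ is the divisor $\mathrm{div}(\phi)\cdot Z$ of \cite{AR}. Wedging with the fundamental cycle therefore gives, for $n=p+k$, a complex
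\begin{equation}\label{gersten}
0\longrightarrow\A^p\longrightarrow\K^p_n\xrightarrow{\ \partial\ }\K^{p-1}_{n-1}\xrightarrow{\ \partial\ }\cdots\xrightarrow{\ \partial\ }\K^1_{k+1}\xrightarrow{\ \partial\ }\K^0_k\longrightarrow0.
\end{equation}

Now forget the constant terms in \eqref{chain}, and identify $\Lambda^{m-k}(\Z^m)^*$ with $\Lambda^k\Z^m$. We obtain a chain $\kappa(\alpha)$ with coefficients in $F_k$. We normalise its sign so that its coefficient on an oriented cell $\sigma$ is the contraction of the positive generator of $\Lambda^dT_\sigma$ with the linear part of $\alpha_\sigma$. Thus $\kappa$ is independent of the chart, and it commutes with boundaries up to sign by Lemma \ref{boundary}. On $\A^p$ it induces the map of Theorem \ref{PD}, and on cycles it gives the tautological chain.

\subsection{Softness}

The following Lemma is our substitute for barycentric coordinates.

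\begin{lemma}\label{coordinates}
Given finitely many affine functions on $\R^m$, there are a finite polyhedral decomposition of $\R^m$ and finitely many PL functions $\phi_i\geq0$, affine on its cells, such that for each cell $\sigma$:
\begin{enumerate}
\item each given function has constant sign on the relative interior of $\sigma$;
\item the nonzero restrictions $\phi_i|_\sigma$ are linearly independent over $\Z$, and their $\Z$-span contains the restrictions of the given functions.
\end{enumerate}
If the given functions are linear, the decomposition can be taken to be a rational fan, with the $\phi_i$ linear on its cones.
\end{lemma}
\begin{proof}
Let $W\subset\R$ be the group generated by the constant terms, and let $M=(\Z^m)^*\oplus W$. This is a lattice of affine functions. Evaluation identifies $\R^m$ with the fibre of
$$\pi:\mathrm{Hom}(M,\R)\longrightarrow\mathrm{Hom}(W,\R)$$
over the inclusion $w:W\hookrightarrow\R$. Since $w$ is injective, it lies in no proper rational subspace.

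By toric resolution, there is a complete unimodular fan in $\mathrm{Hom}(M,\R)$ refining the hyperplane arrangement of the given functions. Our cells are the sets $\sigma=\tilde\sigma\cap\pi^{-1}(w)$, for the cones $\tilde\sigma$ whose relative interiors meet $\pi^{-1}(w)$. For each ray $i$, let $\phi_i$ be linear on cones, equal to one on the primitive generator of $i$, and zero on the other rays. By unimodularity, the $\phi_i$ with $i\subset\tilde\sigma$ form a basis of $M|_{\tilde\sigma}$. The others vanish on $\tilde\sigma$.

It remains to see that $M|_{\tilde\sigma}\to M|_\sigma$ is injective. Let $V$ be the span of $\tilde\sigma$, and suppose $h\in M$ vanishes on $\sigma$. Then $h$ vanishes on the affine space $V\cap\pi^{-1}(w)$. Hence the rational subspace $V\cap\ker h$ contains $V\cap\ker\pi$, and its image under $\pi$ contains $w$. That image is rational, so it is everything. It follows that $V\subset\ker h$.

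The last assertion is the case $W=0$.
\end{proof}

We also need a variant of $\K_d^b$ on a fan $S$. Call a chain \emph{conical} if its cells are rational cones and its weights involve only linear functions. Balanced conical chains on open conical subsets of $S\setminus0$ form sheaves on the link $(S\setminus0)/\R_{>0}$.

\begin{proposition}\label{soft}
For $b\geq1$, the sheaves $\K^b_d$ and their conical variants are soft.
\end{proposition}
\begin{proof}
Softness is a local property \cite[II.3.4]{God}. It is therefore enough to extend a section $\alpha$, given near a compact subset $K$ of a chart, to a compactly supported section. By compactness, we may assume that $\alpha$ is described by finitely many cells over a finite union $U\supset K$ of open boxes.

Apply Lemma \ref{coordinates} to the functions which define the boxes and the cells, together with those appearing in the weights. For $I=\{i_1<\dots<i_b\}$, put $\phi_I=\phi_{i_1}\wedge\dots\wedge\phi_{i_b}$. On each $d$-cell with interior in $U$ we can write
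\begin{equation}\label{symbols}
\alpha_\sigma=\sum_Iz_I(\sigma)\,\phi_I|_\sigma,\qquad z_I(\sigma)\in\Z,
\end{equation}
with $z_I(\sigma)=0$ if $\phi_I|_\sigma=0$. Set $z_I=0$ on the other cells. For a $(d-1)$-cell $\tau$ with interior in $U$, the nonzero $\phi_I|_\tau$ are linearly independent. Hence the integer weights $z_I$ are balanced at $\tau$ whenever $\phi_I|_\tau\neq0$.

Choose a PL function $\psi\geq0$ with compact support in $U$ which exceeds every $\phi_i$ near $K$. Define
$$\alpha'=\sum_Iz_I\cdot\min(\phi_{i_1},\psi)\wedge\phi_{i_2}\wedge\dots\wedge\phi_{i_b}.$$
Each summand is balanced: along any $(d-1)$-cell, either $z_I$ is balanced or one of the factors vanishes identically. The section $\alpha'$ has compact support and equals $\alpha$ near $K$.

In the conical case, replace the boxes by open rational cones, and take the $\phi_i$ and $\psi$ to be linear on cones.
\end{proof}

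\subsection{Local exactness}

\begin{proposition}\label{exact}
On a smooth tropical variety, the complex \eqref{gersten} is exact.
\end{proposition}
\begin{proof}
Let $S$ be a Bergman fan of dimension $n$. Let $D_p(S)$ be the complex whose term of degree $i$ consists of the balanced conical $(n-i)$-chains of weight $p-i$ on all of $S$. If $S$ is the tangent cone at $y$, the stalk of $\K_{n-\bullet}^{p-\bullet}$ at $y$ is
$$\bigoplus_sD_{p-s}(S)\otimes\Lambda^s\R.$$
By \eqref{stalk} and the flatness of $\Lambda^s\R$, it suffices to prove that $D_p(S)$ resolves the stalk $\Omega^p_0$ at the origin. Both vanish for $p>n$, so let $k=n-p\geq0$. We use induction on $n$, the case $n=0$ being clear.

Let $v\in S\setminus0$, and let $V$ be the smallest rational subspace containing $v$. A rational linear function which vanishes at $v$ vanishes on $V$. So near $v$ every rational cone is invariant under $V$, and $S$ agrees with $V\times S'$ for a Bergman fan $S'$ of smaller dimension. The stalk of the conical complex at the point $[v]$ of the link is
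$$\bigoplus_jD_{p-j}(S')\otimes\Lambda^jT_V^*.$$
By induction, the conical complex resolves $\Omega^p$ on the link. Its terms of degree less than $p$ are soft. Thus its complex of global sections $D^\circ$ computes $H^i(S\setminus0,\Omega^p)$ for $i\leq p$. By Theorem \ref{PD},
$$\kappa:H^i(D^\circ)\xrightarrow{\ \cong\ }H^{BM}_{n-i}(S\setminus0,F_k)\qquad(i\leq p).$$

We now put back the origin. If $n-i\geq2$, neither side changes. Suppose $n-i=1$. For a conical chain, $c(\alpha)$ involves no constants, so it is the same as $\kappa(\alpha)$. By Lemma \ref{boundary}, a conical $1$-chain is balanced and closed at the origin exactly when $\kappa(\alpha)$ has no boundary there. So both sides are replaced by the kernel of the boundary map to $F_k(0)$. We obtain
$$H^i(D_p(S))\cong H^{BM}_{n-i}(S,F_k)\cong H^i(S,\Omega^p)\qquad(i\leq\min(p,n-1)).$$
Since $S$ is a cone, the last group is $\Omega^p_0$ for $i=0$ and vanishes otherwise.

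Only the case $i=p=n$ remains. The origin is $\partial$ of any rational ray in $S$ weighted by its primitive linear function, so this cohomology group vanishes too.
\end{proof}

\subsection{The Bloch formula}

Propositions \ref{soft} and \ref{exact} give, on any smooth $Y$, an isomorphism
\begin{equation}\label{class}
\cl:\K_k^0(Y)/\partial\K^1_{k+1}(Y)\xrightarrow{\ \cong\ }\HH^{p,p}(Y).
\end{equation}

\begin{lemma}\label{compatibility}
The class $\cl$ commutes with restriction to open sets. Up to sign, it has the following properties.
\begin{enumerate}
\item $\cl(Z\times Z')=\cl(Z)\times\cl(Z')$.
\item For a cycle $\Gamma$ on $C\times Y$, the class $\cl(\Gamma_c)$ is the restriction of $\cl(\Gamma)$ to $\{c\}\times Y$.
\item The image of $\cl(Z)$ in $H^p(Y,\Omega^p)$ is Poincar\'e dual to the tautological class of $Z$.
\item On a tropical affine manifold, $\cl(Z)$ is Poincar\'e dual to $c(Z)=\sum_\sigma w_\sigma[\sigma]\otimes\ell_\sigma$, where $w_\sigma$ are the weights of $Z$.
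\end{enumerate}
\end{lemma}
\begin{proof}
In each case we extend the operation to a map of resolutions. For (1), use the product $(\alpha\times\alpha')_{\sigma\times\sigma'}=\alpha_\sigma\wedge\alpha'_{\sigma'}$, which satisfies the Leibniz rule. For (2), use
$$\alpha\longmapsto\partial(\phi_c\wedge\alpha)+\phi_c\wedge\partial\alpha.$$
This commutes with $\partial$. By \eqref{leibniz}, it takes values in chains on $\{c\}\times Y$, it is restriction on $\A^p$, and it sends $\Gamma$ to $\Gamma_c$. For (3), use $\kappa$. For (4), use $c$, which maps to the resolution of the local system $\A^p$ by co-oriented chains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_bloch}]
By \eqref{class}, we must show that $\partial\K^1_{k+1}(Y)$ is the group of rationally trivial cycles.

Let $\alpha\in\K^1_{k+1}(Y)$. By softness it is a finite sum of sections with compact support in charts, so assume it is one of these. As in \eqref{symbols}, write $\alpha=\sum_iz_i\phi_i$, where $z_i$ is supported in the support of $\alpha$ and is balanced where $\phi_i>0$. On $Y\times\R$, with second coordinate $t$, consider
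$$\tilde\alpha=\sum_i(z_i\times\R)\cdot\big(\max(t,\phi_i)-\max(t,0)\big).$$
The $i$-th function vanishes wherever $\phi_i$ does, so $\tilde\alpha$ is balanced. The cycle $\partial\tilde\alpha$ equals $\partial\alpha\times\R$ for $t<0$ and vanishes for large $t$. Thus $\partial\alpha$ is rationally trivial.

Conversely, $\A^p_{Y\times\R}$ is the inverse image of $\A^p_Y\oplus t\wedge\A_Y^{p-1}$. Hence for every interval $I$,
$$\HH^{p,p}(Y\times I)=\HH^{p,p}(Y)\oplus t\wedge\HH^{p-1,p}(Y),$$
compatibly with restriction. Let $\Gamma$ be a rational equivalence from $Z_-$ to $Z_+$. Restricting to the two ends, we see that the first component of $\cl(\Gamma)$ is both $\pm\cl(Z_-)$ and $\pm\cl(Z_+)$, with the same sign. So $\cl(Z_+-Z_-)=0$.
\end{proof}

\begin{corollary}\label{nilpotence}
If $Y$ is closed and $Z$ is homologically trivial, then $Z^{\times r}$ is rationally trivial for large $r$.
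\end{corollary}
\begin{proof}
By Lemma \ref{compatibility}(3), the class $\cl(Z)$ comes from $H^p(Y,\R\wedge\A^{p-1})$. Cohomology on a compact space commutes with filtered colimits. So the class comes from $H^p(Y,W\wedge\A^{p-1})$ for a finitely generated group $W\subset\R$. If $r>\operatorname{rank}W$, then $\Lambda^rW=0$, and the product map $(W\wedge\A^{p-1})^{\boxtimes r}\to\A^{rp}$ is zero. Thus $\cl(Z^{\times r})=0$, and Theorem \ref{intro_bloch} applies to $Y^r$.
\end{proof}

\section{Algebraic equivalence}\label{algebraic}

Algebraic equivalence is defined over curves, and algebraic Lagrangian cobordism over polarised tori. In this Section we show that the two kinds of base produce the same classes, and describe these classes without reference to a base.

Let $Y$ be closed and smooth. Recall that a polarisation on $A=\R^g/\Gamma_1$ is a homomorphism $\theta:\Gamma_1\to(\Z^g)^*$ for which $\langle\theta(\gamma),\gamma'\rangle$ is symmetric and positive definite. Wedging with a constant $t\in\R$ gives a map $\HH^{p-1,q}(Y)\to\HH^{p,q}(Y)$.

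\begin{definition}
Classes $\xi_1,\dots,\xi_g\in\HH^{p-1,q}(Y)$ form a \emph{polarised family} if there is a real symmetric positive definite matrix $P$ such that
$$\sum_jP_{ij}\wedge\xi_j=0\quad\text{in }\HH^{p,q}(Y)\quad\text{for every }i.$$
Let $\HH^{p,q}_{alg}(Y)$ be the subgroup generated by the classes $t\wedge\xi$, where $t\in\R$ and $\xi$ belongs to a polarised family.
\end{definition}

\begin{proposition}\label{three_groups}
The following subgroups of $\HH^{p,q}(Y)$ coincide:
\begin{enumerate}
\item $\HH^{p,q}_{alg}(Y)$;
\item the group generated by $\zeta|_a-\zeta|_{a'}$, for $A$ a polarised torus, $a,a'\in A$ and $\zeta\in\HH^{p,q}(A\times Y)$;
\item the group generated by $\zeta|_c-\zeta|_{c'}$, for $C$ a curve, $c,c'\in C$ and $\zeta\in\HH^{p,q}(C\times Y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
$(1)\subset(2)$. Given a polarised family, let $A=\R^g/P\Z^g$, with coordinates $u_j$ on $\R^g$. Consider the subsheaf of $\A^p_{A\times Y}$ whose pullback to $\R^g\times Y$ is
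$$\mathcal G=\A^p_Y\oplus\bigoplus_ju_j\wedge\A_Y^{p-1}.$$
Its cohomology is computed by the Koszul complex of the operators $T_i-1$ on Godement cochains $C^\bullet(Y,\mathcal G)$, where $T_i$ are the generating deck transformations. The operator $T_i-1$ kills the first summand and sends $u_j\wedge x$ to $P_{ij}\wedge x$.

Choose cocycles $x_j$ representing $\xi_j$, and cochains $y_i$ with values in $\A^p_Y$ such that $dy_i=\sum_jP_{ij}\wedge x_j$. Since every $T_l-1$ kills every $y_i$, the pair $\big(\sum_ju_j\wedge x_j,(\pm y_i)_i\big)$ is a Koszul cocycle. Its class $\zeta$ satisfies
\begin{equation}\label{universal}
\zeta|_a=\sum_ja_j\wedge\xi_j\qquad(a\in\R^g).
\end{equation}

$(2)\subset(3)$. The domains of linearity of the theta function
$$x\longmapsto\max_{\gamma\in\Gamma_1}\big(\langle\theta(\gamma),x\rangle-\tfrac12\langle\theta(\gamma),\gamma\rangle\big)$$
form a periodic decomposition of $\R^g$ into polytopes. Its $1$-skeleton, weighted by the lattice volumes of the dual faces, is balanced. Replacing each edge of weight $w$ by $w$ parallel edges, we obtain a curve $C$ with a tropical map $C\to A$ whose edge directions span $\R^g$. Any two points of $A$ are joined by a chain of short segments in these directions. Each segment lies on a translate of $C\to A$, and we pull $\zeta$ back along these translates.

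$(3)\subset(1)$. Let $U\subset C$ be a small open star. Integration from its centre splits $\Aff_U$ as $\R\oplus\Omega^1_U$. The wedge of two functions vanishing at the centre is zero on each edge. Hence $\A^p_{U\times Y}=\A^p_Y\oplus(\Omega^1_U\boxtimes\A_Y^{p-1})$, and
$$\HH^{p,q}(U\times Y)=\HH^{p,q}(Y)\oplus\big(\Omega^1(U)\otimes\HH^{p-1,q}(Y)\big).$$
On each edge, the second component of $\zeta$ is its contraction with the unit tangent vector. These components therefore glue to a global $1$-form on $C$ with coefficients in $\HH^{p-1,q}(Y)$. Such a form is the same as a $1$-cycle of the graph with these coefficients. We can thus write it as $\sum_j\eta_j\otimes\xi_j$, where $\eta_j\in H^0(C,\Omega^1)$ correspond to a basis $\gamma_j$ of $H_1(C;\Z)$. Along any path,
$$\zeta|_c-\zeta|_{c'}=\sum_j\Big(\int_{c'}^c\eta_j\Big)\wedge\xi_j.$$
Applying this to the loops $\gamma_i$ gives $\sum_jP_{ij}\wedge\xi_j=0$, where $P_{ij}=\int_{\gamma_i}\eta_j$ is the polarisation matrix of $C$. So the $\xi_j$ form a polarised family.
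\end{proof}

\begin{theorem}\label{alg_theorem}
A cycle $Z$ of codimension $p$ on $Y$ is algebraically trivial if and only if $\cl(Z)\in\HH^{p,p}_{alg}(Y)$.
\end{theorem}
\begin{proof}
By Theorem \ref{intro_bloch} for $C\times Y$, every element of $\HH^{p,p}(C\times Y)$ is the class of a cycle. By Lemma \ref{compatibility}(2), the classes of algebraically trivial cycles therefore form the group (3) above. Finally, the cycles in the kernel of $\cl$ are rationally trivial, hence algebraically trivial.
\end{proof}

\section{(Algebraic) Lagrangian cobordism groups of torus fibrations}\label{symplectic}

In this Section, $B$ is a closed oriented tropical affine manifold of dimension $n$, and $R=\Z[1/(2\cdot n!)]$. We attach classes in $\HH^{p,q}(B)\otimes R$ to Lagrangians in $X(B)$, and show that they are complete invariants over $R$.

The group $\Cob^{or}(X(B))$ consists of closed oriented immersed Lagrangians modulo oriented immersed cobordism, with disjoint union as the sum. Following \cite{Cor25}, an \emph{algebraic Lagrangian cobordism} is a closed oriented immersed Lagrangian $\Gamma$ in $\overline{X(A)}\times X(B)$ which surjects onto $A$, where $A$ is a polarised torus. For a regular value $a$ of $\Gamma\to A$, the preimage of $a$ is an immersed Lagrangian $\Gamma(F_a)$ in $X(B)$. The group $\algcob^{or}(X(B))$ is defined by the relations $\Gamma(F_a)=\Gamma(F_{a'})$. It is a quotient of $\Cob^{or}(X(B))$, since a cobordism can be doubled \cite[Section 4.1]{Cor25}. The surjectivity condition can always be met by adding to $\Gamma$ the product of the zero section of $X(A)$ with a fixed Lagrangian, so we ignore it.

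\subsection{The Chern character of a Lagrangian}

Write $\w=d\vartheta$ on $T^*B$, where $\vartheta$ is the tautological form. Given a smooth map $f:V\to B$, let $\mathcal S_f$ be the sheaf of pairs $(u,\beta)$, where $u$ is a lift of $f$ to $X(B)$ and $\beta$ is a primitive of $u^*\w$. Fibrewise addition makes it a sheaf of groups.

\begin{lemma}\label{torsor}
There is an exact sequence of sheaves on $V$,
$$0\longrightarrow f^*\Aff\longrightarrow C^\infty(f^*T^*B\times\R)\longrightarrow\mathcal S_f\longrightarrow0,$$
whose maps are $h\mapsto(dh\circ f,h\circ f)$ and $(\xi,z)\mapsto([\xi],\xi^*\vartheta-dz)$.
\end{lemma}
\begin{proof}
Locally $u$ lifts to a map $\xi$ into $T^*B$, and the closed form $\xi^*\vartheta-\beta$ has a primitive $z$. A pair $(\xi,z)$ lies in the kernel exactly when, locally, $\xi=dh\circ f$ for an affine function $h$ and $z-h\circ f$ is constant. This constant can be absorbed into $h$.
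\end{proof}

The connecting map assigns to a global pair a class in $H^1(V,f^*\Aff)$. For a Lagrangian $u:L\to X(B)$ with projection $f$, let $\lambda_L$ be the class of $(u,0)$. When $L$ is a section, this is its familiar class in $H^1(B,\Aff)$; see \cite{MBc}.

Since $TX(B)$ is the pullback of $TB\otimes\C$, a Lagrangian also has a stable Gauss map $g_L:L\to U/SO$. The ring $H^*(U/SO;\Z[\frac12])$ is exterior on generators $\mu_1,\mu_5,\mu_9,\dots$. Their pullbacks to $H^*(L;R)$ are the \emph{Maslov classes} of $L$.

\begin{definition}
For a monomial $\mu$ in these generators, of degree $|\mu|$, put
$$\ch^p_\mu(L):=\frac1{p!}f_*\big(g_L^*\mu\cup\lambda_L^p\big)\in\HH^{p,p+|\mu|}(B)\otimes R.$$
Here $f_*$ is the Gysin map between closed oriented $n$-manifolds. The \emph{Chern character} of $L$ is
$$\ch(L):=\sum_p\pm\cl^{-1}\big(\ch_1^p(L)\big)\in CH_*(B)\otimes R,$$
with signs normalised by the following Proposition.
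\end{definition}

Let $Z$ be a $k$-cycle and $U$ a regular neighbourhood of its support. For each $k$-cell $\sigma$, let $D_\sigma$ be a properly embedded disc in $U$ meeting $Z$ transversely in a single interior point of $\sigma$. We call $L$ a \emph{lift} of $Z$ if $f(L)\subset U$ and, over a neighbourhood of each $D_\sigma$, it covers the periodised conormal bundle of $\sigma$ with degree $w_\sigma$. Fibres are lifts of points, and the Lagrangians $L_C$ of \cite{Cor25} are lifts of curves.

\begin{proposition}\label{lifts}
If $L$ is a lift of a $k$-cycle $Z$, then $\ch(L)$ is $Z$ plus cycles of dimension less than $k$.
\end{proposition}
\begin{proof}
The Poincar\'e dual of $f_*\lambda_L^p$ comes from $H_{n-p}(U,\A^p)=H_{n-p}(|Z|,\A^p)$. This group vanishes for $n-p>k$. For $n-p=k$, the class is a cellular cycle, whose coefficient on $\sigma$ is the value of $\lambda_L^p$ on $f^{-1}(D_\sigma)$. On the conormal bundle $\vartheta$ vanishes, so we can take $z=0$ in Lemma \ref{torsor}. The monodromy of these local lifts identifies the fundamental group of the conormal torus with $I_\sigma$. The coefficient is therefore $\pm p!\,w_\sigma\ell_\sigma$, and Lemma \ref{compatibility}(4) applies.
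\end{proof}

\subsection{Main result}

We use the following form of the Gromov--Lees $h$-principle. A \emph{formal Lagrangian} in $M^{2n}$ is a closed oriented $n$-manifold $L$ with a map $u:L\to M$, a primitive $\beta$ of $u^*\w$ taken up to exact forms, and a stable Lagrangian bundle map $TL\to TM$ covering $u$. Bordisms carry the same data.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{RF}}]\label{hprinciple}
The assignment $u\mapsto(u,0,du)$ is an isomorphism from $\Cob^{or}(M)$ to the bordism group of formal Lagrangians. Every formal Lagrangian is homotopic to a Lagrangian immersion of the same manifold.
\end{theorem}

\begin{theorem}\label{full_mirror}
The classes $\ch_\mu^p$ define isomorphisms
\begin{align*}
\Cob^{or}(X(B))\otimes R&\cong\bigoplus_{\mu,p}\HH^{p,p+|\mu|}(B)\otimes R,\\
\algcob^{or}(X(B))\otimes R&\cong\bigoplus_{\mu,p}\big(\HH^{p,p+|\mu|}(B)/\HH_{alg}^{p,p+|\mu|}(B)\big)\otimes R,
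\end{align*}
where $\mu$ runs over the monomial basis of $H^*(U/SO;R)$.
\end{theorem}
\begin{proof}
\emph{Step 1: reduction to homology.} Apply the classifying space functor to the local system $\Aff$. This gives a bundle $E\to B$ with fibres $K(\Aff_b,1)$ and a universal class $\lambda\in H^1(E,\Aff)$. Vertical homotopy classes of lifts of $f:V\to B$ to $E$ correspond to elements of $H^1(V,f^*\Aff)$.

The middle sheaf in Lemma \ref{torsor} is fine. So every element of $H^1(V,f^*\Aff)$ is the class of a pair $(u,\beta)$. Two pairs with the same class differ by a global section of that sheaf, hence are the ends of a pair on $V\times[0,1]$. After adding collars to bordisms, we may therefore replace the data $(u,\beta)$ in Theorem \ref{hprinciple} by a map to $E$.

A stable Lagrangian bundle map amounts to a map $g:L\to U/SO$ and a stable isomorphism $TL\cong f^*TB\oplus g^*\nu$, where $\nu$ is the tautological stable bundle. By Pontryagin--Thom, $\Cob^{or}(X(B))$ is then $\pi_n$ of the Thom spectrum of an oriented virtual bundle of rank zero over $E\times U/SO$. The positive stable stems are finite, and have no $l$-torsion below degree $2l-3$ for a prime $l$. So those of degrees $1,\dots,n$ vanish after tensoring with $R$. The Hurewicz and Thom maps therefore give
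$$\Cob^{or}(X(B))\otimes R\cong H_n(E\times U/SO;R)\cong\bigoplus_\mu H_{n-|\mu|}(E;R).$$

\emph{Step 2: the homology of $E$.} For a torsion-free abelian group $G$, we have $H_p(K(G,1);\Z)=\Lambda^pG$, and evaluation of $\lambda^p$ is multiplication by $\pm p!$. Thus cap product with the classes $\lambda^p/p!$, for $p\leq n$, gives a map
$$C_\bullet(E;R)\longrightarrow\bigoplus_{p\leq n}C_{\bullet-p}(B,\A^p\otimes R)$$
which on the homology of a fibre is bijective in degrees at most $n$ and surjective in all degrees. Comparison of Serre spectral sequences gives
\begin{equation}\label{leray_hirsch}
H_m(E;R)\cong\bigoplus_pH_{m-p}(B,\A^p)\otimes R\qquad(m\leq n).
\end{equation}
Poincar\'e duality on $B$ now gives the first isomorphism. By construction, its components are the $\ch^p_\mu$ up to sign.

\emph{Step 3: restriction to a fibre.} Negating covectors identifies $\overline{X(A)}\times X(B)$ with $X(A\times B)$. For an algebraic Lagrangian cobordism $\Gamma$, a regular value $a$, and $p\leq n$, we claim that
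\begin{equation}\label{restriction}
\ch^p_\mu(\Gamma(F_a))=\pm\ch^p_\mu(\Gamma)|_a.
\end{equation}
Gysin maps commute with transverse pullback, so we only need to compare the classes $\lambda$ and the Gauss maps.

A local lift $(\xi_A,\xi_B,z)$ for $\Gamma$ as in Lemma \ref{torsor} restricts to a local lift $(\xi_B,z)$ for $\Gamma(F_a)$. This is equivariant for the restriction $\Aff_{A\times B}\to\Aff_B$ at $a$. So $\lambda_\Gamma$ restricts to $\lambda_{\Gamma(F_a)}$.

Along $\Gamma(F_a)$, apply to $T\Gamma$ the linear symplectic maps $(x,y)\mapsto(sx,s^{-1}y)$ of $TA\oplus T^*A$. Since $T\Gamma$ surjects onto $TA$, the result converges to $TA\oplus T\Gamma(F_a)$ as $s\to\infty$. The stable Gauss maps are therefore homotopic. This proves \eqref{restriction}.

\emph{Step 4: the relations.} By \eqref{restriction} and Proposition \ref{three_groups}, each relation $\Gamma(F_a)-\Gamma(F_{a'})$ maps into $\bigoplus\HH_{alg}^{p,p+|\mu|}(B)\otimes R$.

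Conversely, fix $(\mu,p)$, a polarised family $\xi_1,\dots,\xi_g\in\HH^{p-1,p+|\mu|}(B)$, and $t\in\R$. Let $A$ and $\zeta$ be as in \eqref{universal}. Apply the first isomorphism to $A\times B$ with rational coefficients. We find a Lagrangian $\Gamma$ and an integer $m>0$ such that $\ch^p_\mu(\Gamma)=m\zeta$ and all other components vanish. After replacing $\Gamma$ and $m$ by a multiple, this holds over $R$ for the finitely many components which enter \eqref{restriction}.

By Sard's theorem, we can choose $a$ so that both $a$ and $a+(t/m)e_1$ are regular values of $\Gamma\to A$. By \eqref{universal}, the corresponding relation maps to $\pm t\wedge\xi_1$ in the summand $(\mu,p)$, and to zero in the others. Such elements generate the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_mirror}]
The subgroup $\Cob^{gr}(X(B))\otimes R$ maps into the summand $\mu=1$. It maps onto this summand. Indeed, the argument of Step 1, with $U/SO$ replaced by a point, shows that formal Lagrangians with constant Gauss map generate $H_n(E;R)$. By Theorem \ref{hprinciple}, these are homotopic to Lagrangian immersions, whose Maslov classes then vanish.

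The first two isomorphisms now follow from Theorems \ref{full_mirror}, \ref{intro_bloch} and \ref{alg_theorem}. For the third, note that $X(B)$ is the bundle of classifying spaces of $T^*_\Z B=\Aff/\R$. Step 2 applies to it as well, and identifies $H_n(E;R)\to H_n(X(B);R)$ with the map induced by $\A^p\to\Omega^p$. So the homologically trivial subgroups correspond, by Lemma \ref{compatibility}(3). The last assertion is Proposition \ref{lifts}.
\end{proof}

\section{Chow and Griffiths groups of tropical tori}\label{tori}

We now make these groups explicit for $B=\R^n/Q\Z^n$, where $Q\in GL(n;\R)$.

\subsection{The filtration}

Let $H^{a,q}=H^q(B,\Omega^a)$. These groups form the exterior algebra on the classes $x_j\in H^{1,0}$ of the coordinate $1$-forms and the classes $\epsilon_i\in H^{0,1}$ dual to the columns $\gamma_i$ of $Q$. Let $\delta$ be the antiderivation of $H^{\bullet,\bullet}\otimes\Lambda^\bullet\R$ which kills the $\epsilon_i$ and the constants, and satisfies
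$$\delta x_j=\sum_i\epsilon_i\otimes Q_{ji}.$$
The subsheaves $F^s\A^p=\Lambda^s\R\wedge\A^{p-s}$ induce a filtration $F^\bullet$ of $\HH^{p,q}(B)$, with $F^{p+1}=0$.

\begin{theorem}\label{filtration}
The group $\mathrm{gr}_F^s\HH^{p,q}(B)$ is the middle cohomology of
$$H^{p-s+1,q-1}\otimes\Lambda^{s-1}\R\xrightarrow{\ \delta\ }H^{p-s,q}\otimes\Lambda^s\R\xrightarrow{\ \delta\ }H^{p-s-1,q+1}\otimes\Lambda^{s+1}\R.$$
For $q=p$ this describes $CH_{n-p}(B)$. The subgroup $F^1$ consists of the homologically trivial cycles, $F^2$ is a $\Q$-vector space, and pullback by multiplication by $m$ acts on $\mathrm{gr}^s_F$ as $m^{2p-s}$.
\end{theorem}
\begin{proof}
The graded pieces of $\A^p$ are the constant sheaves $\Omega^{p-s}\otimes\Lambda^s\R$. So the spectral sequence of the filtration has first page $H^{p-s,q}\otimes\Lambda^s\R$. It is multiplicative, and $d_1x_j$ records the periods of $x_j$. Hence $d_1=\pm\delta$.

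Multiplication by $m$ acts on the term $(s,q)$ as $m^{p-s+q}$. The differential $d_r$ commutes with this action and changes the exponent by $1-r$. For $r\geq2$ its image is therefore torsion. But the terms of the second page with $s\geq2$ are $\Q$-vector spaces, so by induction $d_r=0$ for all $r\geq2$. The remaining assertions follow from Theorem \ref{intro_bloch} and Lemma \ref{compatibility}.
\end{proof}

This is the structure which Beauville conjectured for the Chow groups of abelian varieties \cite{Bea}. The piece $s=0$ is the kernel of the eigenwave operator of \cite{MZ}, as in the tropical Hodge conjecture of \cite{AP20}. The pieces $s\geq1$ describe the kernel of the cycle class map.

\begin{example}
Let $n=2$, and let $W$ be the $\Q$-span of the entries of $Q$. Then $F^2CH_0(B)=\Lambda^2(\R/W)$. The alternating sum of the corners of a coordinate rectangle with sides $a,b$ has class $\pm a\wedge b$, by Lemma \ref{compatibility}(4). So the alternating sum of the four fibres over these corners is torsion in $\Cob^{or}(X(B))$ exactly when $a$ and $b$ are $\Q$-linearly dependent modulo $W$.
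\end{example}

\subsection{Numerical equivalence}

A cycle is \emph{numerically trivial} if it has intersection number zero with every cycle of complementary dimension. On a torus, this number is computed after a generic translation, and equals the Poincar\'e pairing of the classes up to sign. The following argument is Lieberman's \cite{Lie}.

\begin{proof}[Proof of Theorem \ref{intro_nilpotence}]
The first assertion is Corollary \ref{nilpotence}. On a torus, the K\"unneth formula shows that $Z$ is homologically trivial if some $Z^{\times r}$ is. It remains to show that on a polarised torus, numerically trivial cycles are homologically trivial.

Let $N$ be the real derivation of $H^{\bullet,\bullet}\otimes\R$ with $Nx_j=\sum_iQ_{ji}\epsilon_i$ and $N\epsilon_i=0$. By Theorem \ref{filtration}, the cycle classes form the group $H^{p,p}\cap\ker N$. The polarisation is a class $\theta\in H^{1,1}\cap\ker N$. By positivity, real changes of basis in $H^{1,0}\otimes\R$ and $H^{0,1}\otimes\R$ achieve
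$$Nx_j=\epsilon_j,\qquad\theta=\pm\sum_jx_j\wedge\epsilon_j.$$

Let $SL(2;\R)$ act on each plane $\langle x_j,\epsilon_j\rangle$. A class of bidegree $(p,p)$ has weight zero, so it is invariant if $N$ kills it. In particular, it is fixed by $SO(2)$. It therefore has Hodge type $(p,p)$ for the complex structure with $(1,0)$-forms $x_j+\sqrt{-1}\,\epsilon_j$, for which $\pm\theta$ is K\"ahler.

The Lefschetz decomposition is rational and commutes with $N$. So the primitive components of a cycle class are rational multiples of cycle classes. The Hodge--Riemann form is definite on real primitive classes of each type $(p',p')$. Hence every nonzero cycle class pairs nontrivially with a cycle class.
\end{proof}

\begin{remark}
The polarisation is needed. If $n=2$ and $Q$ is triangular with three $\Q$-linearly independent entries, then $H^{1,1}\cap\ker N$ has rank one. It contains the class of a circle with self-intersection zero, which is numerically but not homologically trivial.
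\end{remark}

\subsection{The Griffiths group of a threefold}

Let $n=3$, and let $Q$ be symmetric and positive definite. Let $\mathcal P\subset\R$ be the group generated by its six $2\times2$ minors. If $Z$ is a homologically trivial $1$-cycle, its tautological chain bounds a $2$-chain $\gamma$ with coefficients in $T_\Z B\cong\Omega^2$. The \emph{flux} of $Z$ \cite{Zha,Cor25} is the integral over $\gamma$ of these coefficient $2$-forms, taken in $\R/\mathcal P$. For a matrix $X$ we write $\langle Q,X\rangle=\sum Q_{ij}X_{ij}$.

We will use two kinds of polarised families.
\begin{enumerate}
\item[(a)] For any class $\eta$, the classes $\epsilon_i\cup\eta$ form a polarised family. Indeed, $\sum_iQ_{ji}\wedge\epsilon_i$ vanishes in $\HH^{1,1}(B)$, being $\pm\delta x_j$.
\item[(b)] For $t>0$, the class $t\wedge\eta$ alone forms a polarised family, since $t\wedge t=0$. Hence $F^2\HH^{2,q}\subset\HH^{2,q}_{alg}$.
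\end{enumerate}

\begin{proposition}\label{threefold}
Suppose that the six minors of $Q$ are linearly independent over $\Q$. Then
$$\Gr_1(B)\cong\Big\{X\in\mathrm{Sym}_3(\R)\ :\ \sum_{i,j}Q_{ij}\wedge X_{ij}=0\text{ in }\Lambda^2\R\Big\}\Big/\,\Pi,$$
where $\Pi$ is a subgroup which $\frac12\langle Q,\cdot\rangle$ maps isomorphically onto $\mathcal P$. The flux of $X$ is $\pm\frac12\langle Q,X\rangle$.
\end{proposition}
\begin{proof}
By Poincar\'e duality, $H^{1,2}=H_1(B,\Omega^1)$ is the group of integer matrices, with basis $E_{ij}=\gamma_i\otimes x_j$. On $H^{1,2}$, the map $\delta$ is $\pm\langle Q,\cdot\rangle$. On $H^{1,2}\otimes\R$, it is $X\mapsto\pm\sum Q_{ij}\wedge X_{ij}$. On $H^{2,1}=H_2(B,\Omega^2)$, it is
$$\delta\big((\gamma_a\wedge\gamma_b)\otimes(x_c\wedge x_d)\big)=\pm\big(Q_{ac}E_{bd}-Q_{ad}E_{bc}-Q_{bc}E_{ad}+Q_{bd}E_{ac}\big).$$
Exchanging $(a,b)$ with $(c,d)$ transposes this matrix, and its pairing with $Q$ is twice a minor. So the group $\Pi$ of symmetric parts of elements of $\delta H^{2,1}$ has six generators, and $\frac12\langle Q,\cdot\rangle$ maps it isomorphically onto $\mathcal P$.

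By Theorem \ref{alg_theorem} and (b), $\Gr_1(B)$ is the quotient of $\mathrm{gr}^1_F\HH^{2,2}$ by the image of $\HH^{2,2}_{alg}$. We claim that this image is that of the real antisymmetric matrices. The class $\theta=\sum x_j\wedge\epsilon_j$ lifts to $\HH^{1,1}$, and the classes $\epsilon_i\wedge\theta$ are a basis of the antisymmetric matrices. This gives one inclusion, by (a).

Conversely, let $\xi_j\in\HH^{1,2}$ be a polarised family with matrix $P$, and let $X_j$ be the symmetric part of the image of $\xi_j$ in $H^{1,2}$. This image is killed by $\delta$, so $\langle Q,X_j\rangle=0$. The relations of the family give $\sum_jP_{ij}X_j\in\Pi$. These elements pair to zero with $Q$, so they vanish. Since $P$ is invertible, every $X_j$ is zero. This proves the claim, and Theorem \ref{filtration} gives the stated isomorphism.

To compute the flux, map $\A^2$ to smooth $1$-forms by $\rho(h\wedge h')=h\,dh'-h'\,dh$. Lift the bounding chain $\gamma$ to a chain $\tilde\gamma$ with coefficients in $\A^2$. Then $c(Z)-\partial\tilde\gamma$ has coefficients in $F^1\A^2$, and its class in $H_1(B,\Omega^1\otimes\R)$ is a matrix whose symmetric part $X$ represents $Z$. Since $\rho(t\wedge h)=t\,dh$ for a constant $t$, integrating $\rho$ over this cycle gives $\pm\langle Q,X\rangle$. On the other hand, $\rho(\ell_\sigma)$ vanishes along $\sigma$, and $d\rho(h\wedge h')=2\,dh\wedge dh'$. By Stokes' theorem, the same integral is twice the flux, up to sign.
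\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_threefold}]
(1) Let $W$ be the $\Q$-span of the entries of $Q$, which has dimension six. The map $X\mapsto\sum Q_{ij}\otimes X_{ij}$ identifies $\mathrm{Sym}_3(\R)$ with $W\otimes\R$. The kernel of $W\otimes\R\to\Lambda^2\R$ is the space of symmetric tensors in $W\otimes W$. By algebraic independence, multiplication maps this space isomorphically onto the $21$-dimensional span $W^2\subset\R$ of the products of two entries. By Proposition \ref{threefold}, the flux is an isomorphism
\begin{equation}\label{flux_iso}
\Gr_1(B)\xrightarrow{\ \cong\ }W^2/\mathcal P\cong\Q^{15}\oplus(\Q/\Z)^6.
\end{equation}

In Theorem \ref{full_mirror} we have $R=\Z[\frac16]$, and only $\mu=1$ and $\mu=\mu_1$ contribute. The homology class of a Lagrangian depends only on the first of these summands. We have $\Gr_3(B)=0$, and $\Gr_2(B)=0$ by (a). Also $\Gr_0(B)=0$, since any two points are joined by a chain of curves, as in the proof of Proposition \ref{three_groups}. So the summand $\mu=1$ contributes $\Gr_1(B)\otimes R$.

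The summand $\mu=\mu_1$ involves $\HH^{0,1}$, $\HH^{1,2}$ and $\HH^{2,3}$. In each of these, $\HH_{alg}=F^1$. This follows from (a) and (b), because $H^{0,2}$ is spanned by the classes $\epsilon_i\wedge\epsilon_j$, and $H^{1,3}$ by the classes $\epsilon_i\wedge\epsilon_j\wedge\theta$. The three quotients by $F^1$ are $H^{0,1}$, the antisymmetric integer matrices, and $H^{2,3}$. Each is free of rank three.

(2) Label the edge lengths as in \cite{Cor25}, with $d=e$. Then
$$Q=\begin{pmatrix}a+d+f&-f&-d\\-f&b+d+f&-d\\-d&-d&c+2d\end{pmatrix}.$$
Each of the monomials $ab$, $ac$, $bc$ occurs in just one minor, namely one of the three principal minors. Up to sign, the other minors are obtained by adding $d^2+2df$ to $ad$, $bd$ and $cf$. So the six minors are linearly independent, and Proposition \ref{threefold} applies.

The integer matrix $X_0=E_{13}+E_{31}-E_{23}-E_{32}$ satisfies $\langle Q,X_0\rangle=0$. For $t\in\R$ we have
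$$\sum Q_{ij}\wedge(tX_0)_{ij}=\langle Q,X_0\rangle\wedge t=0.$$
Thus $tX_0$ defines a class in $\Gr_1(B)$ with zero flux. It lies in $\Pi$ only when $t=0$, because $\langle Q,\cdot\rangle$ is injective on $\Pi$. The symplectic assertion follows from Theorem \ref{intro_mirror}.
\end{proof}

\section{Some additional remarks}\label{remarks}

\subsection{The Ceresa cycle as a plane quartic}

In the setting of \eqref{flux_iso}, the substitution $Q_{ij}\mapsto y_iy_j$ identifies $\Gr_1(B)\otimes\Q$ with the $15$-dimensional space of ternary quartics. Let $C$ be a curve of type $K4$ with algebraically independent edge lengths. By Proposition \ref{lifts}, the Chern character of the nullhomologous Lagrangian $L_C-L_C^-$ is algebraically equivalent to $C-C^-$. Zharkov's value $-ad$ for the flux of this cycle becomes
$$y_1y_2y_3(y_1+y_2+y_3).$$
This is the equation of four general lines, the stable quartic with dual graph $K4$. Classically, Collino--Pirola \cite{CP} recover the equation of a plane quartic from the infinitesimal invariant of its Ceresa cycle. The complexes of Theorem \ref{filtration} are analogues of the Koszul complexes in which such invariants live \cite{Gre}.

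\subsection{Rigidity and the scope of the results}

Our cycles have weights of both signs, and our Lagrangians and cobordisms need not be unobstructed. Sheridan--Smith \cite{SS} also study effective equivalence and unobstructed cobordism, which are finer relations, and we make no claim about them. Theorem \ref{intro_threefold}(1) shows that a symplectic version of Nori's theorem would need a finer relation than oriented algebraic Lagrangian cobordism.

We have also assumed throughout that tropical varieties are smooth and have no points at infinity. In particular, Theorem \ref{intro_nilpotence} does not address the singular or non-compact varieties allowed in \cite{Cor26}, and Theorem \ref{intro_mirror} does not address torus fibrations with singular fibres.

\begin{thebibliography}{Cor26}

\bibitem[ACM]{ACM} O. Amini, D. Corey and L. Monin, \emph{Tropical Abel--Jacobi theory}, arXiv:2504.14415.

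\bibitem[AHR]{AHR} L. Allermann, S. Hampe and J. Rau, \emph{On rational equivalence in tropical geometry}, Canad. J. Math. 68 (2016).

\bibitem[AP20]{AP20} O. Amini and M. Piquerez, \emph{Tropical Clemens--Schmid sequence and existence of tropical cycles with a given cohomology class}, arXiv:2012.13142.

\bibitem[AP24]{AP24} O. Amini and M. Piquerez, \emph{Homological smoothness and Deligne resolution for tropical fans}, arXiv:2405.05718.

\bibitem[AR]{AR} L. Allermann and J. Rau, \emph{First steps in tropical intersection theory}, Math. Z. 264 (2010).

\bibitem[Bar]{Bar} F. Bardelli, \emph{Curves of genus three on a general abelian threefold and the non-finite generation of the Griffiths group}, Lecture Notes in Math. 1399, Springer, 1989.

\bibitem[Bea]{Bea} A. Beauville, \emph{Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math. Ann. 273 (1986).

\bibitem[Cor25]{Cor25} A. Corradini, \emph{Algebraic Lagrangian cobordisms, flux and the Lagrangian Ceresa cycle}, arXiv:2501.12850.

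\bibitem[Cor26]{Cor26} A. Corradini, \emph{Algebraically trivial tropical cycles are smash-nilpotent}, arXiv:2608.21988.

\bibitem[CP]{CP} A. Collino and G. P. Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. 78 (1995).

\bibitem[Est]{Est} A. Esterov, \emph{Tropical varieties with polynomial weights and corner loci of piecewise polynomials}, arXiv:1012.5800.

\bibitem[God]{God} R. Godement, \emph{Topologie alg\'ebrique et th\'eorie des faisceaux}, Hermann, 1958.

\bibitem[Gre]{Gre} M. Green, \emph{Griffiths' infinitesimal invariant and the Abel--Jacobi map}, J. Differential Geom. 29 (1989).

\bibitem[GS]{GS} A. Gross and F. Shokrieh, \emph{A sheaf-theoretic approach to tropical homology}, J. Algebra 635 (2023).

\bibitem[Hau]{Hau} L. Haug, \emph{The Lagrangian cobordism group of $T^2$}, Selecta Math. 21 (2015).

\bibitem[JRS]{JRS} P. Jell, J. Rau and K. Shaw, \emph{Lefschetz $(1,1)$-theorem in tropical geometry}, \'Epijournal G\'eom. Alg\'ebrique 2 (2018).

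\bibitem[Lie]{Lie} D. Lieberman, \emph{Numerical and homological equivalence of algebraic cycles on Hodge manifolds}, Amer. J. Math. 90 (1968).

\bibitem[MBa]{MBa} \'A. Mu\~niz-Brea, \emph{Lagrangian cobordisms and K-theory of symplectic bielliptic surfaces}, arXiv:2403.17098.

\bibitem[MBb]{MBb} \'A. Mu\~niz-Brea, \emph{Dimensionality of tropical Chow groups}, arXiv:2408.12417.

\bibitem[MBc]{MBc} \'A. Mu\~niz-Brea, \emph{Fourier transforms and a filtration on the Lagrangian cobordism group of tori}, arXiv:2411.16543.

\bibitem[Mih]{Mih} A. Mihatsch, \emph{On tropical intersection theory}, arXiv:2107.12067.

\bibitem[Mik]{Mik} R. Mikami, \emph{Tropical analogs of Milnor $K$-groups and tropicalizations of Zariski--Riemann spaces}, arXiv:2009.04677.

\bibitem[MZ]{MZ} G. Mikhalkin and I. Zharkov, \emph{Tropical eigenwave and intermediate Jacobians}, in Homological mirror symmetry and tropical geometry, Springer, 2014.

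\bibitem[Nor]{Nor} M. Nori, \emph{Cycles on the generic abelian threefold}, Proc. Indian Acad. Sci. Math. Sci. 99 (1989).

\bibitem[Qui]{Qui} D. Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[RF]{RF} D. Rathel-Fournier, \emph{On cobordism groups of Lagrangian immersions}, arXiv:2409.14651.

\bibitem[SS]{SS} N. Sheridan and I. Smith, \emph{Lagrangian cobordism and tropical curves}, J. Reine Angew. Math. 774 (2021).

\bibitem[Zha]{Zha} I. Zharkov, \emph{$C$ is not equivalent to $C^-$ in its Jacobian: a tropical point of view}, Int. Math. Res. Not. 2015, no. 3.

\end{thebibliography}

\end{document}
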